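\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Stable harmonic maps from pinched spheres:
 counterexamples and the asymptotic pinching constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\cal K}}
\newcommand{\OO}{{\cal O}}
\newcommand{\W}{{\cal W}}
\newcommand{\Rm}{{\cal R}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\half}{{\textstyle{1\over 2}}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\fin}{\hfill\rule{3mm}{3mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\noindent
{\bf Summary.}
By a theorem of Xin, stable harmonic maps from a round sphere of dimension
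$n\ge 3$ are constant. We show that this fails for $\delta$-pinched spheres
whenever $n\ge 4$ and $\delta<(n-3)/(n-1)$. So the quarter-pinching conjecture
for harmonic maps from a pinched manifold is false in every dimension $n\ge 4$,
and no pinching constant works in all dimensions. We then prove that
$(n-3)/(n-1)$ is the optimal constant up to an error of order $n^{-2}$.

\noindent
{\bf Running Title:} Stable Harmonic Maps from Pinched Spheres.

\section{Introduction}

Our purpose is to find how much curvature pinching is needed before a simply
connected manifold ceases to be the domain of a non-constant stable harmonic
map. We begin with the terminology and the history.

\bigskip

\noindent{\bf A.}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge 3$. A smooth map
$\phi$ from $M$ to a Riemannian manifold is {\it harmonic} if it is a critical
point of the energy
$$E(\phi)=\half\int_M|d\phi|^2\,dv_g .$$
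It is {\it stable} if the Hessian of $E$ at $\phi$ is non-negative, and
{\it strictly stable} if the Hessian is positive definite. We call $M$
{\it $\delta$-pinched} if its sectional curvatures all lie in $[\delta,1]$. The
two bounds are the same at all points of $M$.

\bigskip

\noindent{\bf B.}
Lawson and Simons \cite{LS} proved that a round sphere contains no stable
currents, and conjectured the same for simply connected, strictly
${1\over4}$-pinched manifolds. For $n\ge3$ the round sphere is neither the
domain (Xin \cite{Xin}) nor the target (Leung \cite{Leung}) of a non-constant
stable harmonic map. The harmonic map form of the conjecture asks for both
properties under strict ${1\over4}$-pinching. The symmetric spaces with these
properties were determined in \cite{HoW} and \cite{Ohnita}.

For targets, Howard \cite{Howard} obtained a sufficient pinching constant
depending on $n$, and Okayasu \cite{Okayasu} showed that $0.83$ suffices in all
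dimensions. For domains, Pan \cite{Pan} obtained a constant depending on $n$.
The same dependence appears for Yang--Mills fields, in the theorem of Ohnita and
Pan \cite{OP} and in the recent work of Han and Wen \cite{HW1,HW2}, where these
questions are surveyed.

We are concerned with domains. Let $\delta_n$ be the supremum of those $\delta$
for which some closed, simply connected, $\delta$-pinched $n$-manifold is the
domain of a non-constant stable harmonic map. The conjecture predicts
$\delta_n\le{1\over4}$, and an analogue of Okayasu's theorem would give
$\sup_n\delta_n<1$.

\bigskip

\noindent{\bf C. Main results:}
Both statements are false.

\bigskip

\noindent{\bf Theorem \ref{th:main} }
Let $n\ge4$ and $\delta_0<{n-3\over n-1}$. There are smooth metrics $g$ and $T$
on $S^n$ such that the sectional curvatures of $g$ lie in $(\delta_0,1)$ and the
identity $(S^n,g)\to(S^n,T)$ is a strictly stable harmonic map. The metric $g$
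can be taken arbitrarily close to the round metric in the $C^1$ topology.

\bigskip

In particular,

\noindent{\bf Corollary \ref{co:quarter} }
In each dimension $n\ge4$ some strictly ${1\over4}$-pinched sphere is the domain
of a non-constant stable harmonic map. For each $\delta<1$ the same holds for
some $\delta$-pinched sphere in all sufficiently high dimensions.

\bigskip

The threshold is essentially the right one:

\noindent{\bf Theorem \ref{th:upper} }
There is an absolute constant $K_0$ such that for all $n\ge4$
$${n-3\over n-1}\ \le\ \delta_n\ \le\ {n-3\over n-1}+{K_0\over n^2}.$$

\bigskip

Here is where the number comes from. Xin's proof sums the second variation over
the conformal gradient fields. The sum is the integral of the energy density
$|d\phi|^2$ against
$$\half(n-2)(n-3)-\half(n-1)(n-2)\kappa,\qquad \kappa=1 .$$
The first term depends continuously on the metric in the $C^1$ topology. In the
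second, $\kappa$ is the curvature at the places where the energy lies. We
construct metrics which are $C^1$-close to the round one and have curvature
between nearly $\delta$ and nearly $1$, while almost all the energy lies where
the curvature is close to $\delta$. The main work is to do this without creating
instabilities at small scales.

The tool is repeated lamination, as in convex integration \cite{Gromov} and
compensated compactness \cite{Tartar}. Laminates which concentrate their mass on
thin layers were used in \cite{CFM} to disprove $L^1$ estimates. Changing the
curvature near a submanifold, at little cost elsewhere, is in the spirit of
Gromov's local flexibility lemma \cite{BH}. Concentrating the energy on layers
only lets us change the curvature of planes transverse to the layers. We reach
the tangential planes by twisting the layers: a twist of angle $\theta$ moves
the curvature by an amount of order $\theta$, and wastes energy of order
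$\theta^2$.

\section{The second variation}

\noindent{\bf A.}
Let $T$ be the pull-back by $\phi$ of the target metric, regarded by means of
$g$ as a non-negative symmetric endomorphism. Its {\it stress} is
$$S=S(T)=\half(\tr T)I-T,\qquad\hbox{so that}\qquad T={\tr S\over n-2}\,I-S .$$
For a matrix $A$ put $\sigma(A)=\half\left((\tr A)^2-\tr A^2\right)$ and
\begin{equation}\label{eq:a}
a_T(A)=\tr(TAA^*)+2\tr(TA^2)-2\tr A\,\tr(TA)+\sigma(A)\tr T .
\end{equation}
For a vector field $V$ write $\nabla V$ for the map $Y\mapsto\nabla_YV$, and
$R_V$ for the Jacobi operator $Y\mapsto R(Y,V)V$.

\begin{lemma}\label{le:second}
Let $\psi_t(x)=\exp_x(tV(x))$. The first and second derivatives of
$E(\phi\circ\psi_t^{-1})$ at $t=0$ are $\int_M\langle S,\nabla V\rangle\,dv_g$ and
\begin{equation}\label{eq:Q}
Q(V)=\int_M\left(a_T(\nabla V)-\langle S,R_V\rangle\right)dv_g .
\end{equation}
\end{lemma}

\pf
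We have $E(\phi\circ\psi_t^{-1})=\half\int\tr_{g_t}T\,dv_{g_t}$ with
$g_t=\psi_t^*g$. With $A=\nabla V$, the Jacobi equation gives
$$g_t=(I+tA)^*(I+tA)-t^2R_V+O(t^3).$$
The derivative of the integrand with respect to the metric is $\half S$. This
gives the first derivative, and the curvature term in the second. The remaining
term is the coefficient of $t^2$ in
$\tr\left(T(I+tA)^{-1}(I+tA^*)^{-1}\right)\det(I+tA)$, which is (\ref{eq:a}).
\fin

Thus $Q\ge0$ for a stable harmonic map. If $T$ is a metric and $\phi$ is the
identity $(M,g)\to(M,T)$, every variation field arises in this way. In that case
$\phi$ is harmonic if and only if $\dv_gS=0$, and then $Q$ is its Hessian.

\bigskip

\noindent{\bf B.}
A quadratic form on matrices is {\it null} if it is a linear combination of
$2\times2$ minors. Let $m_{ij}=A_{ii}A_{jj}-A_{ij}A_{ji}$. In an orthonormal
basis which diagonalizes $T$,
\begin{equation}\label{eq:diag}
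a_T(A)=\sum_iT_{ii}\Big(\sum_jA_{ij}^2-2\sum_jm_{ij}+\sum_{j<k}m_{jk}\Big).
\end{equation}
We write $v\otimes\xi$ for the map $Y\mapsto\langle\xi,Y\rangle v$. For a unit
vector $\nu\in\R^n$ let
$$\Pi_\nu=I-\nu\otimes\nu,\qquad T_\nu=\nu\otimes\nu+{\Pi_\nu\over n-1},\qquad
\sigma_\nu(A)=\sigma(\Pi_\nu A\Pi_\nu).$$
Then $\tr T_\nu=2$, $S(T_\nu)\nu=0$, and $\sigma_\nu$ is null. For an
orthonormal basis $\{e_j\}$,
\begin{equation}\label{eq:sums}
\sum_jT_{e_j}=2I,\qquad\sum_j\sigma_{e_j}=(n-2)\sigma,\qquad
\sum_j|A\Pi_{e_j}|^2=(n-1)|A|^2 .
\end{equation}

\begin{lemma}\label{le:positive}
If $\gamma<2{n-3\over n-1}$ is close enough to $2{n-3\over n-1}$, there is
$c>0$ such that
$$a_{T_\nu}(A)\ge\gamma\,\sigma_\nu(A)+2c|A|^2\quad\hbox{for all }A,\ \nu .$$
\end{lemma}

\pf
Take $\nu=e_n$. Then $T_\nu$ is the average over $p<n$ of the matrices
$e_p\otimes e_p+e_n\otimes e_n$. By (\ref{eq:diag}) the form belonging to such a
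matrix is
$$(A_{pp}-A_{nn})^2+(A_{pn}+A_{np})^2+\sum_{j\ne p,n}(A_{pj}^2+A_{nj}^2)
+2\!\!\sum_{i<j<n,\ i,j\ne p}\!\!m_{ij}.$$
Hence $a_{T_\nu}=W+2{n-3\over n-1}\sigma_\nu$, where $W$ is a sum of squares
which vanishes only on multiples of $I$. Since $\sigma_\nu(I)>0$, the form
$W+\epsilon\sigma_\nu$ is positive definite for small $\epsilon>0$.
\fin

\section{Lowering the curvature where the energy lies}

\noindent{\bf A.}
In this section we work on the open unit ball $B$ of $\R^n$, with curvature
linearized. Algebraic curvature tensors are viewed as quadratic forms on
$\Lambda^2\R^n$, and $R^1=\sum_{i<j}(e_i\wedge e_j)^2$ is that of the unit
sphere. For a field $h$ of symmetric matrices let
$$\Rm(h)_{ijkl}=\half\left(\partial_j\partial_kh_{il}+\partial_i\partial_lh_{jk}
-\partial_i\partial_kh_{jl}-\partial_j\partial_lh_{ik}\right).$$
For a unit vector $\xi$ let $\W_\xi$ be the span of the tensors
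$(\xi\wedge v)^2$, $v\in\R^n$. For a function $F$ of one variable,
$\Rm(F(\xi\cdot x)\,v\otimes v)=-\half F''(\xi\cdot x)(\xi\wedge v)^2$.

Fix $\gamma$ and $c$ as in lemma \ref{le:positive}, and numbers
$0<\delta_-<\delta<1<\delta_+<2$ and $\eta>0$. Let $\K$ be the set of curvature
tensors with sectional curvatures in $(\delta_-,\delta_+)$. It is bounded, open
and convex. Let
$$\OO=\{R\in\K:\ |R-\delta R^1|<\eta\}.$$
A {\it triple} $t=(T,N,C)$ consists of a positive definite matrix $T$, a null
form $N$ and a non-negative quadratic form $C$, such that $a_T\ge N+C$. Triples
form a convex cone.

\begin{definition}
The {\rm loss} $L(t,R)$ of a triple $t=(T,N,C)$ at $R\in\K$ is the infimum of
those $\ell$ for which there are compact sets $\K'\subset\K$, $\OO'\subset\OO$
and smooth symmetric matrix fields $T_j,h_j$ on $B$, $j=1,2,\dots$, such that:
\begin{enumerate}
\item[(i)] $T_j>0$, $\dv S(T_j)=0$, and $T_j-T$ and $h_j$ have compact support;
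\item[(ii)] $R_j=R+\Rm(h_j)$ takes its values in $\K'$, and
$\int_{\{R_j\notin\OO'\}}\tr T_j\le\ell|B|$;
\item[(iii)] whenever $V_j\to V$ weakly in $H^1(B,\R^n)$,
$$\liminf_{j\to\infty}\int_B(a_{T_j}-N)(\nabla V_j)\ge\int_BC(\nabla V).$$
\end{enumerate}
\end{definition}

Conditions (i) and (iii) stand for harmonicity and stability. The loss measures
the energy which we fail to place where the curvature is close to $\delta$. Such
a sequence can be moved to any ball of centre $x_0$ and radius $r$, by taking
$T_j((x-x_0)/r)$ and $r^2h_j((x-x_0)/r)$.

Non-negative quadratic forms give weakly lower semicontinuous functionals. So
the constant sequence shows that
\begin{equation}\label{eq:L1}
L(t,R)\le\tr T,\qquad\hbox{and}\qquad L(t,R)=0\ \hbox{ if }R\in\OO .
\end{equation}
Replacing $T_j$ by $wT_j+T^0$ shows that
\begin{equation}\label{eq:L2}
L(wt+t^0,R)\le wL(t,R)+\tr T^0
\end{equation}
for $w>0$ and $t^0=(T^0,N^0,C^0)$ a triple or zero. The loss is invariant under
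the simultaneous action of $O(n)$ on $t$ and $R$. It is upper semicontinuous in
$R$, because small translates of $\K'$ and $\OO'$ stay inside $\K$ and $\OO$.

\bigskip

\noindent{\bf B.}
Let $\xi$ be a unit vector and let $\chi_1<0<\chi_2$. Define $\lambda_1$ and
$\lambda_2$ by $\lambda_1+\lambda_2=1$ and $\lambda_1\chi_1+\lambda_2\chi_2=0$.
By an {\it oscillation} we mean a family of functions
$$\chi_s(x)=\zeta(x)\chi(\xi\cdot x/s),\qquad s\to0,$$
where $\zeta\in C_c^\infty(B,[0,1])$ and $\chi:\R\to[\chi_1,\chi_2]$ is smooth,
of period $1$ and mean zero. Then $\chi_s\to0$ weakly$^*$ in $L^\infty$. If
$Z_s\to0$ weakly in $H^1(B)$, then $Z_s\to0$ in $L^2$, and integration by parts
gives
\begin{equation}\label{eq:weak}
\chi_s\,\partial_vZ_s\to0\quad\hbox{weakly in $L^2$, for every }v\perp\xi .
\end{equation}

\begin{lemma}\label{le:laminate}
Suppose that for $i=1,2$
$$t_i=(T+\chi_iT',\ N+\chi_iN',\ \hat C+\chi_iC')\quad\hbox{is a triple},
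\qquad R+\chi_iR'\in\K,$$
where $S(T')\xi=0$ and $R'\in\W_\xi$. Let $0\le C\le\hat C$, and suppose that
\begin{equation}\label{eq:star}
\liminf_{s\to0}\int_B\left(\hat C+\chi_s(N'+C')\right)(\nabla V_s)
\ge\int_BC(\nabla V)
\end{equation}
for every oscillation $\chi_s$ and whenever $V_s\to V$ weakly in $H^1$. Then
$$L\left((T,N,C),R\right)\le\sum_{i=1,2}\lambda_iL(t_i,R+\chi_iR').$$
\end{lemma}

\pf
Fix $\epsilon>0$. Choose $\chi$ equal to $\chi_i$ on an interval of length
$\lambda_i-\epsilon$ in each period. Choose $\zeta=1$ on a concentric ball of
volume $(1-\epsilon)|B|$. Let $F$ be periodic with $F''=\chi$, and put
$u_s=s^2\zeta F(\xi\cdot x/s)$.

Choose a symmetric matrix $H$ with $\Rm(F(\xi\cdot x)H)=F''(\xi\cdot x)R'$, and
let $h_s=u_sH$. With $S'=S(T')$, the tensor
$$\Omega_{ikjl}=\xi_k\xi_lS'_{ij}+\xi_i\xi_jS'_{kl}
-\xi_k\xi_jS'_{il}-\xi_i\xi_lS'_{kj}$$
is skew in $(i,k)$ and in $(j,l)$, and symmetric under exchange of these pairs.
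Also $\sum_{k,l}\Omega_{ikjl}\xi_k\xi_l=S'_{ij}$. So the equation
$$S(T_s)_{ij}=S(T)_{ij}+\sum_{k,l}\Omega_{ikjl}\,\partial_k\partial_lu_s$$
defines a symmetric field $T_s$ with $\dv S(T_s)=0$. We have
$$T_s=T+\chi_sT'+O(s),\qquad R+\Rm(h_s)=R+\chi_sR'+O(s),$$
with no error on the ball where $\zeta=1$. By convexity, for small $s$ the field
$T_s$ is positive and the curvature stays in a fixed compact subset of $\K$.

For each small $s$ choose finitely many disjoint balls, in the region where
$\zeta=1$, on each of which $\chi_s$ is constantly $\chi_1$ or $\chi_2$. By
Vitali's theorem we can make those of type $i$ fill a fraction
$\lambda_i+O(\epsilon)$ of $B$. In each ball of type $i$ insert the $j$-th term
of a sequence which realizes $L(t_i,R+\chi_iR')$ to within $\epsilon$. That is,
replace $T_s$ by its first component and add its second component to $h_s$. Call
the result $(T_{s,j},h_{s,j})$. It satisfies (i). It satisfies (ii) with
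$$\ell=\sum_i\lambda_iL(t_i,R+\chi_iR')+O(\epsilon),$$
and with compact sets independent of $s$ and $j$.

It remains to arrange (iii). Fix $s$, let $V_j\to V'$ weakly in the unit ball of
$H^1$, and write
$$a_{T_{s,j}}-N=(a_{T_{s,j}}-N-\chi_sN')+\chi_sN' .$$
In the inserted balls, (iii) applies to the first term. Outside them the first
term is at least $\hat C+\chi_sC'-Ks|\cdot|^2$, where $\hat C+\chi_sC'\ge0$ and
$K$ is independent of $s$. The integral of the second term converges, since
minors of gradients are weakly continuous as distributions. Thus
$$\liminf_{j\to\infty}\int_B(a_{T_{s,j}}-N)(\nabla V_j)\ge
\int_B\left(\hat C+\chi_s(N'+C')\right)(\nabla V')-Ks .$$
It follows that there is $j=j(s)$ with the following property. For every $V$ in
the unit ball of $H^1$ there is $V'$ in that ball with $\|V-V'\|_{L^2}\le s$ and
$$\int_B(a_{T_{s,j}}-N)(\nabla V)\ge
\int_B\left(\hat C+\chi_s(N'+C')\right)(\nabla V')-(K+1)s .$$
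For otherwise take a counterexample $V_j$ for each $j$. The weak limit of a
subsequence would serve as $V'$ for its late terms.

Now let $s\to0$. If $V_s\to V$ weakly, we may assume by homogeneity that the
$V_s$ lie in the unit ball. Then also $V'_s\to V$ weakly, and (\ref{eq:star})
gives (iii) for the sequence $(T_{s,j(s)},h_{s,j(s)})$. Finally let
$\epsilon\to0$.
\fin

\noindent{\bf C.}
We use two kinds of laminate. By lemma \ref{le:positive},
$$t_\nu=(T_\nu,\ \gamma\sigma_\nu,\ C_\nu),\qquad C_\nu(A)=c|A\Pi_\nu|^2,$$
is a triple, with $c|A|^2$ to spare. Put
$$f(\nu,R)=L(t_\nu,R)\in[0,2].$$
By invariance under $O(n)$, the function $f$ is upper semicontinuous in the pair
$(\nu,R)$. Note that the form $U_\nu=\gamma\sigma_\nu+C_\nu$ depends only on
$A\Pi_\nu$.

The first laminate concentrates the energy on thin layers normal to $\nu$.

\begin{lemma}\label{le:concentrate}
Let $R\in\K$.

(a) If $D\in\W_\nu$ and $R+D\in\K$, then $f(\nu,R)=f(\nu,R+D)$.

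(b) For every triple $t$ we have $L(t_\nu+t,R)\le f(\nu,R)+L(t,R)$.
\end{lemma}

\pf
We apply lemma \ref{le:laminate} with $\xi=\nu$ and $t_i=(1+\chi_i)t_\nu+t$,
where $t=0$ in case (a). For small $\epsilon,\lambda>0$ we take
$$1+\chi_1=\epsilon,\qquad\lambda_2=\lambda,\qquad\hbox{so that}\qquad
\lambda(1+\chi_2)\le1 .$$
Let $C=\hat C$ be the third component of $t_\nu+t$.

To check (\ref{eq:star}) write $V_s=V+Z_s$ and expand
$(\hat C+\chi_sU_\nu)(\nabla V_s)$. The terms in $V$ alone contribute
$\int C(\nabla V)$ in the limit. The cross terms contribute nothing, by
(\ref{eq:weak}). Among the terms in $Z_s$ alone, $\hat C+\chi_sC_\nu\ge0$. For
the last one take $\nu=e_n$. Then
$$2\sigma_\nu(\nabla Z)=\sum_{i,j<n}\partial_i\left(Z_i\partial_jZ_j
-Z_j\partial_jZ_i\right),$$
and $\partial_i\chi_s$ is bounded for $i<n$. So
$\int\chi_s\sigma_\nu(\nabla Z_s)\to0$, and (\ref{eq:star}) holds.

For (a) take $R'=D/\chi_2$. The two curvature tensors are $R+D$ and
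$R-{\lambda\over1-\lambda}D$, which lie in $\K$ for small $\lambda$. By
(\ref{eq:L2}), $f(\nu,R)\le f(\nu,R+D)+2\epsilon$. Let $\epsilon\to0$, and then
exchange $R$ and $R+D$.

For (b) take $R'=0$. If $T$ is the first component of $t$, then (\ref{eq:L2})
gives
$$L(t_\nu+t,R)\le\left(f(\nu,R)+\lambda\tr T\right)
+\left(L(t,R)+2\epsilon\right).$$
Let $\lambda$ and $\epsilon$ tend to zero.
\fin

The second laminate twists the layers.

\begin{lemma}\label{le:twist}
There is a constant $K$ with the following property. Let $\nu,a,b$ be
orthonormal, let $\theta>0$ be small, and put
$\nu_\pm=\nu\cos\theta\pm b\sin\theta$. If $D\in\W_a$ and $R\pm D\in\K$, then
$$f(\nu,R)\le\half f(\nu_+,R+D)+\half f(\nu_-,R-D)+K\theta^2 .$$
\end{lemma}

\pf
Let $\beta=K_1\theta^2$, with $K_1$ a large constant, and put
$$t^0=t_\nu-\half(1-\beta)(t_{\nu_+}+t_{\nu_-})
+\left(0,0,\half\beta c|\cdot|^2\right).$$
Then $t^0=\beta t_\nu+(0,0,\half\beta c|\cdot|^2)+O(\theta^2)$, with an error
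bound independent of $K_1$. Because of the room to spare in $t_\nu$, this is a
triple if $K_1$ is large. Its first component has trace $2\beta$.

We apply lemma \ref{le:laminate} with $\xi=a$, $\chi_1=-1$, $\chi_2=1$, $R'=D$
and the two triples $(1-\beta)t_{\nu_\mp}+t^0$. Here
$$T=T_\nu,\qquad N=\gamma\sigma_\nu,\qquad
\hat C=C_\nu+\half\beta c|\cdot|^2,$$
and we take $C=C_\nu$. The matrix $T'$ is a multiple of
$\nu\otimes b+b\otimes\nu$, so $S(T')a=0$. In view of (\ref{eq:L2}), the result
follows once (\ref{eq:star}) is checked.

The form $G=N'+C'=\half(1-\beta)(U_{\nu_+}-U_{\nu_-})$ has coefficients
$O(\theta)$. It vanishes on the subspace of matrices $v\otimes\nu$. Indeed null
forms vanish on matrices of rank one, and
$C_{\nu_\pm}(v\otimes\nu)=c|v|^2\sin^2\theta$ for both signs. Write $V_s=V+Z_s$
and
$$\nabla Z_s=Y_s+\partial_\nu Z_s\otimes\nu,\qquad Y_s=(\nabla Z_s)\Pi_\nu .$$
In the expansion of $(\hat C+\chi_sG)(\nabla V_s)$, the integrals of
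$$\chi_sG(\nabla V),\qquad\hat C(\nabla V,\nabla Z_s),\qquad
\chi_sG(\nabla V,\partial_\nu Z_s\otimes\nu)$$
tend to zero. For the last of these we use (\ref{eq:weak}) and $\nu\perp a$.
What remains is pointwise at least
$$C_\nu(\nabla V)+c|Y_s|^2+\half\beta c\left(|\nabla V|^2+|\nabla Z_s|^2\right)
-K_2\theta|Y_s|\left(|\nabla V|+|\nabla Z_s|\right),$$
with $K_2$ independent of $K_1$. This is at least $C_\nu(\nabla V)$ as soon as
$K_1\ge K_2^2/c^2$.
\fin

\noindent{\bf D.}
Combining the two laminates, we can move the curvature in every direction that
we need.

\begin{proposition}\label{pr:zero}
For every unit vector $\nu$ we have $f(\nu,R^1)=0$.
\end{proposition}

\pf
Let $E_\nu$ be the set of curvature tensors $D$ such that $f(\nu,\cdot)$ is
constant on every segment in $\K$ parallel to $D$. It is a linear space, since a
segment in $\K$ parallel to $D_1+D_2$ can be replaced by a fine staircase in
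$\K$. We have $E_{\rho\nu}=\rho E_\nu$ for $\rho\in O(n)$, and
$\W_\nu\subset E_\nu$ by lemma \ref{le:concentrate}.

Let $\nu,a,b$ be orthonormal. Let $\rho_\varphi$ be the rotation through the
angle $\varphi$ in the plane of $\nu$ and $b$, turning $\nu$ towards $b$. Let
$X$ be its infinitesimal generator, acting on curvature tensors. We claim:
\begin{equation}\label{eq:claim}
D\in E_\nu\cap\W_a\quad\Longrightarrow\quad XD\in E_\nu .
\end{equation}

Take a segment in $\K$ parallel to $XD$, with either orientation. After
multiplying $D$ by a small real number we may suppose that it runs from $R$ to
$R-\tau XD$, with $\tau>0$, and that its closed $3|D|$-neighbourhood lies in
$\K$. It suffices to prove $f(\nu,R)\le f(\nu,R-\tau XD)$.

Put $\nu_\varphi=\rho_\varphi\nu$ and $D_\varphi=\rho_\varphi D$. Since
$\rho_\varphi$ fixes $a$, we have $D_\varphi\in E_{\nu_\varphi}\cap\W_a$. Let
$\tilde R$ be within $\half|D|$ of the segment. Apply lemma \ref{le:twist} with
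$D_\varphi$, and then use $D_{\varphi\pm\theta}\in E_{\nu_{\varphi\pm\theta}}$.
This gives
\begin{equation}\label{eq:step}
f(\nu_\varphi,\tilde R)\le\half\sum_\pm
f\left(\nu_{\varphi\pm\theta},\ \tilde R\pm(D_\varphi-D_{\varphi\pm\theta})\right)
+K\theta^2 .
\end{equation}
For both signs the displacement is the same to first order:
$$\pm(D_\varphi-D_{\varphi\pm\theta})=-\theta XD+O(\theta|\varphi|+\theta^2).$$

Let $\theta=\tau/m$ and iterate (\ref{eq:step}) $m$ times, starting from
$\varphi=0$ and $\tilde R=R$. The angle performs a simple random walk with step
$\theta$. We stop the iteration if $|\varphi|$ exceeds $\theta^{1/4}$. By
Kolmogorov's inequality this has probability at most
$m\theta^2/\theta^{1/2}=\tau\theta^{1/2}$. Until then, the curvature after $i$
steps is $R-i\theta XD+O(\theta^{1/4})$, so (\ref{eq:step}) applies at each step
when $m$ is large. Since $f\le2$, we obtain
$$f(\nu,R)\le\sup f(\nu',\tilde R)+2\tau\theta^{1/2}+K\tau\theta .$$
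The supremum is over the pairs $(\nu',\tilde R)$ within $O(\theta^{1/4})$ of
$(\nu,R-\tau XD)$. Letting $m\to\infty$ and using upper semicontinuity, we get
(\ref{eq:claim}).

Now $D_1=(a\wedge\nu)^2$ lies in $\W_\nu\cap\W_a$. By (\ref{eq:claim}),
$$D_2=XD_1=\left(a\wedge(b+\nu)\right)^2-(a\wedge b)^2-(a\wedge\nu)^2$$
lies in $E_\nu$, and it also lies in $\W_a$. By (\ref{eq:claim}) again,
$$XD_2=2(a\wedge b)^2-2(a\wedge\nu)^2\in E_\nu .$$
So $E_\nu$ contains $(e_i\wedge e_j)^2$ for all $i,j$, whenever $\{e_i\}$ is an
orthonormal basis containing $\nu$. Hence $R^1\in E_\nu$, and
$f(\nu,R^1)=f(\nu,\delta R^1)=0$ by (\ref{eq:L1}).
\fin

The next statement is all that we use from this section.

\begin{corollary}\label{co:cell}
For every $\ell>0$ there are smooth symmetric matrix fields $T,h$ on $B$ and a
constant $c_1>0$ such that:
\begin{enumerate}
\item[(a)] $T>0$, $\dv S(T)=0$, and $T-2I$ and $h$ have compact support;
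\item[(b)] $R=R^1+\Rm(h)$ takes values in $\K$, and
$\int_{\{R\notin\OO\}}\tr T\le\ell|B|$;
\item[(c)] for all $V\in H^1(B,\R^n)$,
$$\int_B\left(a_T-(n-2)\gamma\sigma\right)(\nabla V)\ge c_1\int_B|\nabla V|^2 .$$
\end{enumerate}
\end{corollary}

\pf
By (\ref{eq:sums}),
$$\sum_jt_{e_j}=\left(2I,\ (n-2)\gamma\sigma,\ (n-1)c|\cdot|^2\right).$$
This triple has zero loss at $R^1$, by proposition \ref{pr:zero} and lemma
\ref{le:concentrate}(b). Take a sequence $(T_j,h_j)$ for it, with $\ell/2$ in
(ii). Fields $V$ with mean zero and $\int|\nabla V|^2=1$ form a bounded set in
$H^1$. So (iii) gives $\epsilon_j\to0$ such that
$$\int_B\left(a_{T_j}-(n-2)\gamma\sigma\right)(\nabla V)
\ge-\epsilon_j\int_B|\nabla V|^2\quad\hbox{for all }V .$$
Let $0<\beta<\min(1,\ell/4n)$, and take $T=(1-\beta)T_j+2\beta I$ and $h=h_j$.
Then (a) and (b) hold. Also (c) holds with $c_1=\beta(n-1)c-\epsilon_j$, which
is positive for large $j$.
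\fin

\section{Stable harmonic maps from pinched spheres}

We now place many small copies of these fields on the round sphere, and correct
the error in the harmonic map equation.

\begin{theorem}\label{th:main}
Let $n\ge4$ and $\delta_0<{n-3\over n-1}$. There are smooth metrics $g$ and $T$
on $S^n$ such that the sectional curvatures of $g$ lie in $(\delta_0,1)$ and the
identity $(S^n,g)\to(S^n,T)$ is a strictly stable harmonic map. The metric $g$
can be taken arbitrarily close to the round metric in the $C^1$ topology.
\end{theorem}

\pf
We may assume $\delta_0>0$. Choose the constants of section 3 so that
$$\delta_0\delta_+<\delta_-<\delta<\half\gamma .$$
This is possible with $\delta_+$ as close to $1$ as we wish. Let $T,h,R$ be
given by corollary \ref{co:cell}, and put $\tilde S=S(T)-(n-2)I$. This field is
divergence free with compact support, so it has mean zero. Thus $S(T)$ has mean
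$(n-2)I$ and $\tr T$ has mean $2n$.

Consider the quadratic forms $P_y(v)=\langle S(T(y)),R(y)_v\rangle$, $y\in B$,
and let $\bar P$ be their mean. We have $\tr R^1_v=(n-1)|v|^2$, and $|S(T)|$ is
bounded by a multiple of $\tr T$. So (b) gives
$$\bar P(v)\le\left((n-1)(n-2)\delta+K_n(\eta+\ell)\right)|v|^2,$$
with $K_n$ depending only on $n$. We fix $\eta$ and $\ell$ so small that
\begin{equation}\label{eq:margin}
\bar P(v)\le\left(\half(n-1)(n-2)\gamma-c_2\right)|v|^2
\quad\hbox{for some }c_2>0 .
\end{equation}
From now on $T$ and $h$ are fixed, and constants may depend on them.

Let $g_0$ be the round metric of $S^n\subset\R^{n+1}$, and let $\Gamma$ be the
group generated by the coordinate reflections. For small $s>0$ choose finitely
many disjoint geodesic balls of radii at most $s$ in the open positive orthant,
so that their images under $\Gamma$ cover all but a volume $s$ of the sphere. On
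such a ball, of radius $r$ and with normal coordinates $x$, define covariant
tensors
$$g=g_0+r^2h(x/r),\qquad S_1=(n-2)g_0+\tilde S(x/r).$$
Extend them to be $\Gamma$-invariant, and equal to $g_0$ and $(n-2)g_0$ outside
the balls. Then $\|g-g_0\|_{C^1}=O(s)$.

In each ball $g_{ij}=\delta_{ij}+O(r^2)$ and $\partial g_{ij}=O(r)$. So the
curvature tensor of $g$ there is $R(x/r)+O(r)$. As $R$ takes values in a compact
subset of $\K$, the sectional curvatures of $g$ lie in $(\delta_-,\delta_+)$ for
small $s$. The same estimates, with $\dv\tilde S=0$, give
$\|\dv_gS_1\|_\infty=O(s)$.

Next we make the stress exactly divergence free. The operator
$Y\mapsto\dv_{g_0}({\cal L}_Yg_0)$ is elliptic and self-adjoint, and its kernel
consists of the Killing fields. No non-zero Killing field is $\Gamma$-invariant,
since a skew matrix commuting with $\Gamma$ is zero. So for $p>n$ this operator
is an isomorphism from $\Gamma$-invariant $W^{2,p}$ fields to $\Gamma$-invariant
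$L^p$ one-forms. The operator $Y\mapsto\dv_g({\cal L}_Yg_0)$ differs from it by
$O(s)$ in norm. Hence we can solve
$$\dv_g({\cal L}_Yg_0)=-\dv_gS_1,\qquad\|Y\|_{W^{2,p}}=O(s),$$
and $Y$ is smooth by elliptic regularity. Put
$$S_*=S_1+{\cal L}_Yg_0,\qquad T_*={\tr_gS_*\over n-2}\,g-S_* .$$
By the Sobolev embedding, $T_*$ equals $T(x/r)+O(s)$ in the balls and
$2g_0+O(s)$ outside them. So $T_*$ is a metric. Its stress is $S_*$, and the
identity $(S^n,g)\to(S^n,T_*)$ is harmonic.

Finally we estimate the Hessian (\ref{eq:Q}). Let $\nabla^0$ and all norms refer
to $g_0$. The derivatives $\nabla V$, $\nabla^0V$ and, in the balls, the
coordinate derivative of $V$ differ by $O(s)|V|$. Apply (c) in each ball, and
the inequality $a_{2I}\ge(n-2)\gamma\sigma+(n-1)c|\cdot|^2$ outside. With
$c_3=\min(c_1,c)$ we get
$$\int a_{T_*}(\nabla V)\,dv_g\ge(n-2)\gamma\int\sigma(\nabla^0V)\,dv_{g_0}
+c_3\|\nabla^0V\|_{L^2}^2-O(s)\|V\|_{H^1}^2 .$$
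Bochner's formula on the round sphere says that
$$\int\sigma(\nabla^0V)\,dv_{g_0}=\half(n-1)\|V\|_{L^2}^2 .$$

In each ball the curvature term of (\ref{eq:Q}) is $P_{x/r}(V)+O(s)|V|^2$. By
the Poincar\'e inequality we may replace $P_{x/r}$ by $\bar P$ in its integral.
The error is $O(r)$ times the squared $H^1$ norm of $V$ on that ball. The set
outside the balls has volume at most $s$, so it contributes
$O(s^{2/n})\|V\|_{H^1}^2$ by the Sobolev inequality. With (\ref{eq:margin}) we
conclude that
$$Q(V)\ge c_3\|\nabla^0V\|_{L^2}^2+c_2\|V\|_{L^2}^2
-O(s^{2/n})\|V\|_{H^1}^2 .$$
So the identity is strictly stable for small $s$. Multiplying $g$ by a constant
affects neither harmonicity nor stability. The metrics $\delta_+g$ and $T_*$
therefore have the required properties.
\fin

Since ${n-3\over n-1}\ge{1\over3}$ for $n\ge4$, and tends to $1$, we have:

\begin{corollary}\label{co:quarter}
In each dimension $n\ge4$ some strictly ${1\over4}$-pinched sphere is the domain
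of a non-constant stable harmonic map. For each $\delta<1$ the same holds for
some $\delta$-pinched sphere in all sufficiently high dimensions.
\end{corollary}

\section{Instability above the threshold}

\noindent{\bf A.}
In this section $K$ denotes absolute constants, independent of $n$. Let $M$ be
closed, simply connected and $\delta$-pinched, with $\delta\ge{9\over16}$, and
put $\epsilon=1-\delta$. We use two classical facts \cite{CE,Kl}. The
injectivity radius of $M$ is at least $\pi$ (Klingenberg). If $p_1,p_2$ realize
the diameter, every point is within $\pi/(2\sqrt\delta)\le2\pi/3$ of one of them
(Berger). Hence there are smooth functions $\omega_1,\omega_2$, with $\omega_i$
supported in the ball $B(p_i,3\pi/4)$, such that
$$\omega_1^2+\omega_2^2=1,\qquad|d\omega_i|\le K .$$

We compare each of these balls with the unit sphere by radial parallel
translation, as Grove, Karcher and Ruh did in \cite{GKR}. Such comparisons were
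applied to harmonic maps by Okayasu \cite{Okayasu}. Let $p$ be one of the two
points, and identify $T_pM$ isometrically with a tangent space of $S^n$. The two
exponential maps give $\Phi:B(p,3\pi/4)\to S^n$. Radial parallel translation
gives a bundle isometry $\Psi:TM\to\Phi^*TS^n$ over this ball. Put
$$\Lambda=\Psi^{-1}d\Phi,\qquad
\Theta=\nabla-\Psi^{-1}\circ\Phi^*\nabla^{S^n}\circ\Psi .$$
Thus $\Theta$ is a one-form with values in skew endomorphisms.

\begin{lemma}\label{le:radial}
In operator norm,
$$\|\Lambda\|\le1,\qquad\|\Lambda-I\|\le K\epsilon,\qquad
\|\Theta(Y)\|\le K\epsilon|Y| .$$
\end{lemma}

\pf
Work in a parallel frame along a radial geodesic of length $r\le3\pi/4$, with
unit tangent $u$. Then $\Lambda u=u$ and $\Theta(u)=0$. For $Y\perp u$ let $J$
be the Jacobi field with $J(0)=0$ and $J(r)=Y$, and put
$\bar J(t)=J'(0)\sin t$. Then
$$\Lambda Y=\bar J(r),\qquad
\Theta(Y)=\int_0^r\left(R(u,J)-R^1(u,\bar J)\right)dt .$$
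Rauch's theorem gives $|J'(0)|\sin t\le|J(t)|\le t|J'(0)|$. Hence
$|\Lambda Y|\le|Y|$, and $|J(t)|\le K|Y|$ for $t\le r$. By polarization,
$\|(R-R^1)(v,w)\|\le K\epsilon|v||w|$. The equation
$$(J-\bar J)''+(J-\bar J)=-(R-R^1)(J,u)u$$
now gives $|J-\bar J|\le K\epsilon|Y|$, and the remaining estimates follow.
\fin

\noindent{\bf B.}
The cut-off functions cost only a bounded amount in the second variation, while
the main terms are of order $n^2$. It is this, with the one-sided bound
$\|\Lambda\|\le1$, which gives the small error below.

\begin{theorem}\label{th:upper}
There is an absolute constant $K_0$ such that for all $n\ge4$
$${n-3\over n-1}\ \le\ \delta_n\ \le\ {n-3\over n-1}+{K_0\over n^2}.$$
\end{theorem}

\pf
The lower bound is theorem \ref{th:main}. For the upper bound let $\phi$ be a
non-constant stable harmonic map from a closed, simply connected,
$\delta$-pinched $M$. We may assume that $n\ge6$, by enlarging $K_0$, and that
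$\delta>{n-3\over n-1}$. Then $\delta>{9\over16}$ and $n\epsilon\le3$.

Consider one of the two balls, with its cut-off function $\omega$. Let
$x_0,\dots,x_n$ be the coordinate functions on $S^n$. Put
$f_\alpha=x_\alpha\circ\Phi$ and
$V_\alpha=\Psi^{-1}\left((\nabla x_\alpha)\circ\Phi\right)$. Then
$$\nabla V_\alpha=-f_\alpha\Lambda+\Theta(\cdot)V_\alpha,$$
$$\sum f_\alpha^2=1,\qquad\sum f_\alpha V_\alpha=0,\qquad
\sum V_\alpha\otimes V_\alpha=I .$$
At a given point let $\{e_i\}$ be an orthonormal basis diagonalizing $T$. Write
$A_i=\Theta(\cdot)e_i$, $\xi=\nabla\omega$ and $\tau=\tr T=|d\phi|^2$. Then
\begin{equation}\label{eq:trace}
\sum_\alpha a_T\left(\nabla(\omega V_\alpha)\right)
=\omega^2a_T(\Lambda)+\sum_ia_T(\omega A_i+e_i\otimes\xi).
\end{equation}

By (\ref{eq:diag}), $a_T$ is a linear combination of products of two matrix
entries, and the absolute values of its coefficients sum to at most $Kn^2\tau$.
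The entries of $\Lambda-I$ are at most $K\epsilon$. Also
$\sum_i(A_i)_{jk}^2=|\Theta(e_k)e_j|^2\le K\epsilon^2$. Hence
$$|a_T(\Lambda-I)|+\sum_i|a_T(A_i)|\le Kn^2\epsilon^2\tau\le K\tau .$$
Expanding (\ref{eq:a}) about $I$ gives
\begin{eqnarray*}
a_T(\Lambda)&=&\half(n-2)(n-3)\tau+a_T(\Lambda-I)\\
&&+\,(n-3)\left(\tau\tr(\Lambda-I)-2\tr\left(T(\Lambda-I)\right)\right).
\end{eqnarray*}
Here $\tr(\Lambda-I)\le0$, because $\|\Lambda\|\le1$, and
$|\tr(T(\Lambda-I))|\le K\epsilon\tau$. So
$$a_T(\Lambda)\le\half(n-2)(n-3)\tau+K\tau .$$

Next, $\sum_ia_T(e_i\otimes\xi)=|\xi|^2\tau\le K\tau$. For the cross terms, the
polar form of (\ref{eq:a}) is
\begin{eqnarray*}
2a_T(A,v\otimes\xi)&=&2\langle Tv,A\xi\rangle+2\langle\xi,(TA+AT)v\rangle
-2\langle Tv,\xi\rangle\tr A\\
&&-\,2\langle v,\xi\rangle\tr(TA)
+\tau\left(\langle v,\xi\rangle\tr A-\langle\xi,Av\rangle\right).
\end{eqnarray*}
Put $A=A_i$, $v=e_i$ and sum over $i$, using
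$\sum_i\langle e_i,w\rangle A_i=\Theta(\cdot)w$. Each term becomes a sum of $n$
values of $\langle\Theta(\cdot)\cdot,\cdot\rangle$, each bounded by
$K\epsilon\tau|\xi|$. So the cross terms total at most
$Kn\epsilon\tau\le K\tau$. Thus (\ref{eq:trace}) is at most
$\half(n-2)(n-3)\omega^2\tau+K\tau$.

The curvature terms sum to $\omega^2\langle S,{\rm Ric}\rangle$, and
$$\langle S,{\rm Ric}\rangle=\sum_iT_{ii}\sum_{j<k,\ j,k\ne i}
\sec(e_j\wedge e_k)\ge\half(n-1)(n-2)\delta\tau .$$
Now add $Q(\omega V_\alpha)$ over $\alpha$ and over both balls. Stability gives
$$0\le\left(\half(n-2)(n-3)-\half(n-1)(n-2)\delta+K\right)\int_M|d\phi|^2\,dv_g .$$
Since $\phi$ is not constant,
$$\delta\le{n-3\over n-1}+{2K\over(n-1)(n-2)},$$
and the theorem follows.
\fin

\noindent{\bf Remark:}
In particular $\delta_n=1-2/n+O(n^{-2})$. We do not know whether
$\delta_n={n-3\over n-1}$ for all large $n$. In dimension three the threshold is
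zero, and the quarter-pinching question for domains is not decided here. The
construction depends on our freedom to choose the target metric, so it does not
apply to Yang--Mills fields.

\end{document}
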